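\documentclass[a4paper, 11pt]{article}

\usepackage{amsmath,amssymb,amsthm,indentfirst,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Friedgut's junta theorem for symmetric convex sets via an analytic form of the dilation inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
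\maketitle

\begin{abstract}
We prove the junta conjecture of De--Nadimpalli--Servedio: a symmetric convex set in Gauss space with total convex influence $I$ is $\ve$-close to a convex cylinder over a subspace of dimension $\exp(CI/\ve)$.
The bound is optimal up to the absolute constant $C$.
The total influence is half of the dilation area, and we derive the theorem from an entropy-type functional form of the dilation inequality, which rests on a new bound for the matrix entropy of a vector-valued function.
As corollaries, we obtain the sharp Kahn--Kalai--Linial inequality conjectured by the same authors, Tikhomirov's conjecture on the randomized Dvoretzky theorem in the $\ell$-position, and an optimal junta theorem for norms.
\end{abstract}
\tableofcontents

\section{Introduction}

Friedgut's junta theorem \cite{Fr98} is a basic structural result in discrete isoperimetry.
It states that a Boolean function on $\{0,1\}^n$ with total influence $I$ is $\ve$-close to a function of $\exp(CI/\ve)$ coordinates.
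It is closely related to the inequality of Kahn--Kalai--Linial \cite{KKL88}, according to which the total influence of a balanced function is large when all individual influences are small.
For a monotone set, the total influence is the rate at which its measure grows with the bias of the coordinates.
Thus Friedgut's theorem describes the monotone sets whose measure grows slowly.

In Gauss space, the role of monotone sets is played by symmetric convex sets, and the change of bias is replaced by dilation.
Let $\gamma_n$ be the standard Gaussian measure on $\R^n$, and let $\K_s^n$ be the class of nonempty open convex sets $K \subset \R^n$ with $K=-K$.
Since the boundary of a convex set is a null set, openness is no restriction.
The following notion is due to De--Nadimpalli--Servedio \cite{DNS22}, whose normalization differs from ours by a factor $\sqrt2$.

\begin{definition}
For $K \in \K_s^n$, set
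$$
A_K \coloneqq \int_K (\Id - x\otimes x)\, d\gamma_n(x).
$$
The convex influence of a unit vector $\theta$ on $K$ is $\langle A_K\theta,\theta\rangle$.
The total influence and the maximal influence of $K$ are
$$
I(K) \coloneqq \tr A_K, \qquad \delta(K) \coloneqq \max_{|\theta|=1} \langle A_K\theta,\theta\rangle.
$$
\end{definition}

The matrix $A_K$ is positive semidefinite by the Brascamp--Lieb inequality \cite{BL76}.
A change of variables gives
\begin{equation}\label{e:Russo}
I(K) = \frac{d}{dt}\Big|_{t=1} \gamma_n(tK).
\end{equation}
Hence $2I(K)$ is the dilation area of $K$ studied by Tsuji \cite{Ts23}.
The Gaussian dilation inequality, which follows from the $S$-inequality of Lata\l a--Oleszkiewicz \cite{LO99} (see \cite[Appendix]{Ts23}), reads
\begin{equation}\label{e:Dil}
I(K) \ge -(1-\gamma_n(K))\log(1-\gamma_n(K)) \ge \gamma_n(K)(1-\gamma_n(K)).
\end{equation}

De--Nadimpalli--Servedio conjectured that Friedgut's theorem holds for convex influences, with the same bound as on the discrete cube \cite[Section 1.4]{DNS22}.
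They proved an analogue of one of its consequences, namely that averaging over a few suitable directions makes the variance of $\one_K$ small.
Our main result confirms the conjecture.
Throughout the paper, $c$ and $C$ denote positive absolute constants, and $\pi_E$ is the orthogonal projection onto a subspace $E$.

\begin{theorem}\label{t:Junta}
For any $K \in \K_s^n$ and $\ve>0$, there exist a subspace $E \subset \R^n$ and a (possibly empty) symmetric convex set $L \subset E$ such that
$$
\dim E \le \exp\left( \frac{C I(K)}{\ve} \right), \qquad \gamma_n\big(K \triangle \pi_E^{-1}(L)\big) \le \ve.
$$
\end{theorem}

No assumption is made on $\gamma_n(K)$, and cubes show that the exponent has the optimal order (see Subsection \ref{s:Opt}).

Our approach comes from \cite{Ts23}.
There it is shown that the dilation inequality with constant $\kappa$ for a probability measure $\nu$ is equivalent to an entropy bound, which for smooth nonnegative symmetric quasi-convex functions takes the form
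\begin{equation}\label{e:Tsuji}
\Ent_\nu(f) \le \frac2\kappa \int \langle x, \nabla f(x)\rangle \, d\nu(x).
\end{equation}
One passes from sets to functions by a co-area formula, and one returns to sets by inserting a steep function of the gauge $\|\cdot\|_K$.
We keep the right hand side of \eqref{e:Tsuji} and both passages, but we use the entropy of a matrix-valued function on the left.
Such an entropy measures the number of directions over which a gradient is spread, and it leads to the following inequality.

\begin{theorem}\label{t:FI}
Let $\R^n = E \oplus H$ be an orthogonal decomposition with $H \ne \{0\}$.
Let $\mu$ be a symmetric log-concave probability measure with a density on $E$, and set $\nu \coloneqq \mu \otimes \gamma_H$, where $\gamma_H$ is the standard Gaussian measure on $H$.
For a symmetric convex Lipschitz function $f \colon \R^n \to [0,\infty)$, set $u \coloneqq e^{-f}$ and
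$$
V \coloneqq \int_E \Var_{\gamma_H}\big(u(y+\cdot)\big)\, d\mu(y), \qquad
\Lambda \coloneqq \max_{\theta \in H,\, |\theta|=1} \int_{\R^n} (\partial_\theta u)^2\, d\nu.
$$
Then
\begin{equation}\label{e:FI}
V \log \frac{V}{\Lambda} \le 48 \int_{\R^n} \langle x, \nabla f(x)\rangle \, d\nu(x).
\end{equation}
\end{theorem}

The case $E=\{0\}$, in which $\nu=\gamma_n$, is included.
The left hand side is read as $0$ when $V=0$, and this covers the case $\Lambda=0$.

The first consequence of these theorems is a Kahn--Kalai--Linial inequality.

\begin{corollary}\label{c:KKL}
Let $K \in \K_s^n$ with $K \neq \R^n$, and set $v \coloneqq \gamma_n(K)(1-\gamma_n(K))$. Then
\begin{equation}\label{e:KKL1}
I(K) \ge c\, v \log \frac{v}{\delta(K)}.
\end{equation}
If $\delta(K) \le \gamma_n(K)/2$, then moreover
\begin{equation}\label{e:KKL2}
I(K) \ge c\, v \log \frac{1}{\delta(K)}.
\end{equation}
\end{corollary}

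In \cite{DNS22}, the bound $I(K) \ge c\,v\sqrt{\log(v/\delta(K))}$ was proved under a smallness assumption on $\delta(K)$ stronger than ours, and \eqref{e:KKL2} was conjectured.

The second consequence concerns almost spherical sections.
A bounded set $K \in \K_s^n$ is in the $\ell$-position (up to scaling) if
$$
\int_{\R^n} \|x\|_K^2\, d\gamma_n \le \int_{\R^n} \|Tx\|_K^2\, d\gamma_n
$$
for all linear maps $T$ with $\det T=1$.
A section $K \cap F$ is $(1+\ve)$-spherical if it lies between two centered Euclidean balls of $F$ whose radii have ratio $1+\ve$.

\begin{corollary}\label{c:Dvo}
Let $K$ be in the $\ell$-position, let $\mathrm{med}$ be the median of $\|\cdot\|_K$ with respect to $\gamma_n$, and let $\ve \in (0,1/2]$.
\begin{itemize}
\item[(1)] We have
$$
\gamma_n\big( \{ x \in \R^n \mid \big| \|x\|_K - \mathrm{med} \big| > \ve\, \mathrm{med} \} \big) \le 2 n^{-c\ve}.
$$
\item[(2)] If $k \le c\ve \log n/\log(1/\ve)$ and $F$ is a Haar distributed $k$-dimensional subspace, then $K \cap F$ is $(1+\ve)$-spherical with probability at least $1-2n^{-c\ve}$.
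\end{itemize}
\end{corollary}

Tikhomirov \cite{Ti18} proved (2) for norms with a $1$-unconditional basis and conjectured that this assumption can be removed.
He also showed that (2) fails in John's position, and that the bound on $k$ is sharp for the cube \cite{Ti14}.
Paouris--Valettas \cite{PV18} proved that every norm has some position in which such estimates hold; their position is constructed for this purpose.
The recent polynomial bound of Klartag--Moshe \cite{KM26} in the existential Dvoretzky theorem uses a different random model and does not concern Haar distributed sections.

Finally, the co-area formula turns Theorem \ref{t:Junta} into a statement on quasi-convex functions (Theorem \ref{t:QC}). For norms it gives the following.

\begin{corollary}\label{c:Norm}
For any norm $\|\cdot\|$ on $\R^n$ and $\ve \in (0,1)$, there exist a subspace $E$ with $\dim E \le e^{C/\ve}$ and a seminorm $\|\cdot\|'$ on $E$ such that
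$$
\int_{\R^n} \big| \|x\| - \|\pi_E x\|' \big|\, d\gamma_n(x) \le \ve \int_{\R^n} \|x\|\, d\gamma_n(x).
$$
\end{corollary}

The first dimension-free junta theorem for norms, due to De--Nadimpalli--O'Donnell--Servedio \cite{DNOS24}, has a doubly exponential bound.
Nadimpalli's sparsification theorem \cite{Na26} gives $\exp(C/\ve^2)$ directions, with an error in $L^2$ and a polyhedral approximant.
Corollary \ref{c:Norm} controls only the dimension and the error in $L^1$, and for this problem its exponent $1/\ve$ is optimal.

Let us indicate the other ideas that we borrow.
Semigroup proofs of matrix-valued logarithmic Sobolev inequalities appear in Gao--Junge--LaRacuente \cite{GJL20}.
The Fisher information used there is in general infinite for fields of rank one, which is why we need Proposition \ref{p:Matrix}.
Its proof regards the derivative of the matrix logarithm as a quantum measurement, as in Beigi--Tomamichel \cite{BT24}.
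Obtaining a bound of the shape $V\log(V/\Lambda)$ by adding up entropies along a decomposition of the variance goes back to Falik--Samorodnitsky \cite{FS07}.
To treat a general measure $\mu$, we use the moment map of Cordero-Erausquin--Klartag \cite{CK15}, Kolesnikov's curvature bound for its Hessian metric \cite{Ko14}, and Fathi's observation that this Hessian is a Stein kernel \cite{Fa19}.

The paper proceeds in the following order.
In Section \ref{s:FI}, we bound the matrix entropy and prove Theorem \ref{t:FI}.
In Section \ref{s:App}, we deduce Theorem \ref{t:Junta} and Corollaries \ref{c:KKL} and \ref{c:Dvo}.
In Section \ref{s:Re}, we return from sets to functions and discuss optimality.
The Appendix provides the moment map with the regularity that we need.

\section{Functional inequality derived from the matrix entropy}\label{s:FI}

This section is devoted to Theorem \ref{t:FI}.
For a linear map between Euclidean spaces, $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the trace norm and the Hilbert--Schmidt norm, and $\langle\cdot,\cdot\rangle_{\rm HS}$ is the inner product of the latter.

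We first work on a complete connected Riemannian manifold $(M,g)$ with a probability measure $d\nu = e^{-U}\, d\mathrm{vol}$, where $U$ is smooth and
\begin{equation}\label{e:CD}
\mathrm{Ric} + \mathrm{Hess}\, U \ge \tfrac12 g.
\end{equation}
Let $P_t$ be the semigroup generated by $\Delta - \langle \nabla U, \nabla \cdot\rangle$.
It is Markov, symmetric in $L^2(\nu)$ and ergodic.
We recall two standard consequences of \eqref{e:CD}, valid for bounded smooth functions $h$ with bounded gradient.

The first is the local logarithmic Sobolev inequality \cite[Theorem 5.5.2]{BGL14}: if $\inf h>0$, then
\begin{equation}\label{e:LocLSI}
P_t(h\log h) - P_t h \log P_t h \le t\, P_t\left( \frac{|\nabla h|^2}{h} \right).
\end{equation}

The second is the pair of derivative formulas of Bismut and Elworthy--Li (see \cite{EL94} and \cite[Section 2.2]{Wa14}).
Fix $x_0 \in M$ and $t>0$.
Let $X$ be the position at time $t$ of the diffusion started at $x_0$, and let $(\mathcal{W}_s)_{s \le t}$ be the damped parallel transport along its path.
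The operator norm of $\mathcal{W}_s$ is at most $e^{-s/2}$, and for $w \in T_{x_0}M$,
\begin{equation}\label{e:Bismut}
\partial_w P_t h(x_0) = \E\langle \nabla h(X), \mathcal{W}_t w\rangle = \E\big[ h(X) \langle N, w\rangle \big].
\end{equation}
Here $\langle N,w\rangle = (\sqrt2\, t)^{-1}\int_0^t \langle \mathcal{W}_s w, dB_s\rangle$, where $dB_s$ is the increment of the driving Brownian motion, parallel transported along the path.
The quadratic variation of $\langle N,w\rangle$ is at most $|w|^2/(2t)$, and hence $\E e^{\langle N,w\rangle} \le e^{|w|^2/(4t)}$.
Let $\Pi$ be an orthogonal projection of rank $r$ on $T_{x_0}M$.
Taking $w=\sqrt t\, \Pi z$ and integrating over a standard Gaussian vector $z$, we get
\begin{equation}\label{e:SubG}
\E \exp\left( \frac t2 |\Pi N|^2 \right) \le 2^{r/2} \le e^{r/2}.
\end{equation}

For a bounded map $\Psi \colon M \to \R^d$, we set $\sigma \coloneqq \int_M \Psi\otimes\Psi\, d\nu$ and define the matrix entropy by
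$$
\Ent_\nu(\Psi\otimes\Psi) \coloneqq \int_M |\Psi|^2 \log |\Psi|^2\, d\nu - \tr(\sigma\log\sigma).
$$

\begin{proposition}\label{p:Matrix}
Assume \eqref{e:CD}. For any bounded smooth map $\Psi\colon M \to \R^d$ with bounded differential,
$$
\Ent_\nu(\Psi\otimes\Psi) \le 6 \int_M |\Psi|\, \|d\Psi\|_1\, d\nu + 12 \int_M \|d\Psi\|_2^2\, d\nu.
$$
\end{proposition}

\begin{proof}
Fix $\alpha>0$, and set $\rho \coloneqq \Psi\otimes\Psi + \alpha\,\Id$ and $\sigma_t \coloneqq P_t\rho$.
These matrices stay in a compact set of positive definite matrices, on which the logarithm is smooth.
Therefore the entries of $\log\sigma_t$ belong to the domain of the Dirichlet form, and for $t>0$,
\begin{equation}\label{e:deBruijn}
-\frac{d}{dt} \int_M \tr(\sigma_t\log\sigma_t)\, d\nu = \int_M \mathcal{I}_t\, d\nu,
\qquad
\mathcal{I}_t \coloneqq \sum_i \tr\big( \partial_{e_i}\sigma_t\; \partial_{e_i}\log\sigma_t \big),
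\end{equation}
where $(e_i)$ is an orthonormal basis of the tangent space.
We fix $t$ and $x_0$ and estimate $\mathcal{I}_t(x_0)$, using the notation of \eqref{e:Bismut}.

The derivative of the logarithm at $\sigma_t(x_0)$ is the linear map
$$
\mathcal{J}(A) \coloneqq \int_0^\infty (\sigma_t(x_0)+s\,\Id)^{-1} A\, (\sigma_t(x_0)+s\,\Id)^{-1}\, ds.
$$
It preserves positive semidefiniteness, it is self-adjoint for the trace pairing, and $\mathcal{J}(\sigma_t(x_0))=\Id$.
Thus $R(x) \coloneqq \mathcal{J}(\rho(x))$ satisfies $R(x)\ge0$ and $\E R(X)=\Id$.
By the second formula in \eqref{e:Bismut},
$$
Z(w) \coloneqq \partial_w \log\sigma_t(x_0) = \E\big[ \langle N,w\rangle R(X) \big].
$$
Expanding the inequality $\E[(\langle N,w\rangle \Id - Z(w)) R(X) (\langle N,w\rangle \Id - Z(w))] \ge 0$, we obtain Kadison's inequality
\begin{equation}\label{e:Kadison}
Z(w)^2 \le \E\big[ \langle N,w\rangle^2 R(X) \big].
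\end{equation}
For $x \in M$, define $S(x) \colon T_{x_0}M \to \R^d$ by $S(x)w \coloneqq Z(w)\Psi(x)$.
The first formula in \eqref{e:Bismut} gives
\begin{equation}\label{e:Fisher}
\mathcal{I}_t(x_0) = 2\sum_i \E\big\langle d\Psi(X)\mathcal{W}_t e_i, Z(e_i)\Psi(X) \big\rangle
= 2\,\E\big\langle d\Psi(X)\mathcal{W}_t, S(X) \big\rangle_{\rm HS}.
\end{equation}

We next estimate the singular values $s_1 \ge s_2 \ge \cdots$ of $S(x)$ for a fixed point $x$. Set
$$
k_x(x') \coloneqq \langle R(x')\Psi(x),\Psi(x)\rangle,
\qquad
\mathcal{E}(x) \coloneqq \E[k_x(X)\log k_x(X)] - \E k_x(X)\log \E k_x(X).
$$
Note that $k_x\ge0$ and $\E k_x(X)=|\Psi(x)|^2$.
Let $\Pi$ be the projection onto the span of the first $r$ right singular vectors of $S(x)$.
By \eqref{e:Kadison}, the dual formula for the entropy and \eqref{e:SubG},
$$
\sum_{j\le r} s_j^2 \le \E\big[ |\Pi N|^2 k_x(X) \big] \le \frac2t \mathcal{E}(x) + \frac rt |\Psi(x)|^2.
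$$
Taking $r$ to be the number of singular values larger than $|\Psi(x)|/\sqrt t$, we find
$$
\sum_j \left( s_j - \frac{|\Psi(x)|}{\sqrt t} \right)_+^2 \le \sum_j \left( s_j^2 - \frac{|\Psi(x)|^2}{t} \right)_+ \le \frac2t \mathcal{E}(x).
$$
Hence $S(x)$ is the sum of a map of operator norm at most $|\Psi(x)|/\sqrt t$ and a map of Hilbert--Schmidt norm at most $\sqrt{2\mathcal{E}(x)/t}$.
It follows from \eqref{e:Fisher} that
\begin{equation}\label{e:Fisher2}
\mathcal{I}_t(x_0) \le 2e^{-t/2}\, \E\left[ \frac{|\Psi(X)|\,\|d\Psi(X)\|_1}{\sqrt t} + \|d\Psi(X)\|_2 \sqrt{\frac{2\mathcal{E}(X)}{t}} \right].
\end{equation}

It remains to bound $\E\,\mathcal{E}(X)$.
Put $R_0(x) \coloneqq \mathcal{J}(\Psi(x)\otimes\Psi(x))$, so that $0\le R_0(x) \le R(x)$.
Since $\mathcal{J}$ is self-adjoint,
$$
k_x(x') = \langle R_0(x)\Psi(x'),\Psi(x')\rangle + \alpha \tr R_0(x).
$$
In particular, either $k_x\equiv0$ or $\inf k_x>0$.
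The Cauchy--Schwarz inequality gives $|\nabla k_x|^2 \le 4k_x \tr(R_0(x)\, d\Psi\, d\Psi^*)$, and \eqref{e:LocLSI} yields
$$
\mathcal{E}(x) \le 4t \tr\big( R_0(x)\, \E[ d\Psi(X)\, d\Psi(X)^* ] \big).
$$
Since $\E R_0(X)\le \Id$, we conclude that $\E\,\mathcal{E}(X) \le 4t\, \E\|d\Psi(X)\|_2^2$.
Combining this with \eqref{e:Fisher2} and the Cauchy--Schwarz inequality, we arrive at
$$
\mathcal{I}_t \le 2e^{-t/2} \left( t^{-1/2} P_t\big(|\Psi|\,\|d\Psi\|_1\big) + \sqrt8\, P_t\big(\|d\Psi\|_2^2\big) \right).
$$
We insert this bound in \eqref{e:deBruijn} and integrate over $t\in(0,\infty)$.
By ergodicity, $\sigma_t \to \sigma+\alpha\,\Id$ in $L^2(\nu)$ as $t \to \infty$.
Since $2\sqrt{2\pi}\le6$ and $4\sqrt8\le12$, letting $\alpha\downarrow0$ completes the proof.
\end{proof}

The next lemma equips a log-concave measure with a metric satisfying \eqref{e:CD}, for which integration by parts produces the right hand side of \eqref{e:Tsuji}.
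It assembles known facts, and its proof is given in the Appendix.

\begin{lemma}\label{l:Moment}
Let $d\mu=e^{-W}dy$ be a probability measure on $\R^k$, where $W$ is smooth and symmetric and $a\,\Id\le\nabla^2W\le b\,\Id$ for some $0<a\le b$.
Then there is a smooth field $\tau$ of symmetric matrices with $b^{-1}\Id\le\tau\le a^{-1}\Id$ such that $(\R^k,\tau^{-1},\mu)$ satisfies \eqref{e:CD}, and
\begin{equation}\label{e:Stein}
\int \tr(\tau\nabla^2\Theta)\, d\mu = \int \langle y,\nabla\Theta(y)\rangle\, d\mu(y)
\end{equation}
for any smooth function $\Theta$ with bounded first and second derivatives.
\end{lemma}

We can now prove the functional inequality.
Convexity enters in order to control the trace norm of a Hessian by a trace.

\begin{proof}[Proof of Theorem \ref{t:FI}]
We first assume that $f$ is smooth with bounded first and second derivatives, and that $\mu$ is as in Lemma \ref{l:Moment} (or $E=\{0\}$).
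Write $x=y+z$ with $y\in E$ and $z\in H$, and extend $\tau$ to $\R^n$ as $\tau(y)\oplus\Id_H$.
The product $(\R^n,\tau^{-1},\nu)$ is complete and satisfies \eqref{e:CD}, and \eqref{e:Stein} holds for $\nu$.
Below, $\nabla$ and $\nabla^2$ are Euclidean.

Set $\Theta\coloneqq u+2f$. We have $0<u\le1$ and
$$
\nabla^2u = u\,\nabla f\otimes\nabla f - u\,\nabla^2f,
\qquad
\nabla^2\Theta = u\,\nabla f\otimes\nabla f + (2-u)\nabla^2f.
$$
Hence $\pm\nabla^2u\le\nabla^2\Theta$ and $\nabla u\otimes\nabla u\le\nabla^2\Theta$, and consequently
\begin{equation}\label{e:Dom}
\|\tau^{1/2}\nabla^2u\,\tau^{1/2}\|_1 \le \tr(\tau\nabla^2\Theta),
\qquad
\langle\tau\nabla u,\nabla u\rangle \le \tr(\tau\nabla^2\Theta).
\end{equation}
Since $f$ is symmetric and convex, $\langle x,\nabla f\rangle\ge0$. Thus \eqref{e:Stein} gives
\begin{equation}\label{e:D}
D \coloneqq \int \tr(\tau\nabla^2\Theta)\, d\nu = \int (2-u)\langle x,\nabla f\rangle\, d\nu \le 2\int \langle x,\nabla f\rangle\, d\nu.
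\end{equation}

Let $Q_s$ be the Ornstein--Uhlenbeck semigroup acting on the variable $z$. We recall that $\nabla_zQ_s=e^{-s}Q_s\nabla_z$ and
\begin{equation}\label{e:OU}
\int_0^\infty \int_H |\nabla_zQ_sh|^2\, d\gamma_H\, ds = \frac12\Var_{\gamma_H}(h).
\end{equation}
We shall apply Proposition \ref{p:Matrix} to
$$
\Psi_s \coloneqq \nabla_zQ_su \colon \R^n\to H.
$$
Let $(e_i)$ be the union of orthonormal bases of $E$ and $H$.
The vectors $w_i\coloneqq\tau^{1/2}e_i$ form an orthonormal frame for the metric $\tau^{-1}$ and do not depend on $z$.
In this frame, $d\Psi_s$ is the matrix
$$
e^{-s}\,\pi_H\, Q_s\big(\tau^{1/2}\nabla^2u\,\tau^{1/2}\big)\,(\pi_E+e^{-s}\pi_H).
$$
By \eqref{e:Dom}, $\int\|d\Psi_s\|_1\,d\nu\le e^{-s}D$.
Since $|u|\le1$, Mehler's formula gives $|\Psi_s|\le e^{-s}/\sqrt{1-e^{-2s}}$. Therefore
$$
\int_0^\infty\!\!\int |\Psi_s|\,\|d\Psi_s\|_1\, d\nu\, ds \le D\int_0^\infty \frac{e^{-2s}}{\sqrt{1-e^{-2s}}}\, ds = D.
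$$
Moreover, $d\Psi_s(w_i)$ equals $\nabla_zQ_s\langle\nabla u,w_i\rangle$ multiplied by $1$ or $e^{-s}$.
Hence, by \eqref{e:OU} and \eqref{e:Dom},
$$
\int_0^\infty\!\!\int \|d\Psi_s\|_2^2\, d\nu\, ds \le \frac12\sum_i\int\langle\nabla u,w_i\rangle^2\, d\nu \le \frac D2.
$$
Proposition \ref{p:Matrix} now yields
\begin{equation}\label{e:Upper}
\int_0^\infty \Ent_\nu(\Psi_s\otimes\Psi_s)\, ds \le 12D.
\end{equation}

For a lower bound, we may suppose that $V>0$.
Set $a_s\coloneqq\int|\Psi_s|^2\,d\nu$, so that $\int_0^\infty a_s\,ds=V/2$ by \eqref{e:OU}.
For a unit vector $\theta\in H$, we have $\langle\Psi_s,\theta\rangle=e^{-s}Q_s\partial_\theta u$.
Thus the matrix $\int\Psi_s\otimes\Psi_s\,d\nu$ has trace $a_s$, and its eigenvalues are at most $e^{-2s}\Lambda$.
We apply Jensen's inequality to $r\log r$, first with respect to $\nu$ and then with respect to $2e^{-2s}ds$, and obtain
$$
\int_0^\infty \Ent_\nu(\Psi_s\otimes\Psi_s)\, ds \ge \int_0^\infty a_s\log\frac{a_s}{e^{-2s}\Lambda}\, ds \ge \frac V2\log\frac V\Lambda.
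$$
Together with \eqref{e:D} and \eqref{e:Upper}, this proves \eqref{e:FI} in the regular case.

For a general $\mu$, convolve it with the Gaussian measure of covariance $a\,\Id$, multiply the density by $e^{-a|y|^2/2}$ and normalize.
The resulting measure satisfies the assumptions of Lemma \ref{l:Moment} with $b=a+a^{-1}$.
As $a\downarrow0$, it converges to $\mu$ against all continuous functions of at most linear growth.
Hence $V$, $\Lambda$ and the right hand side of \eqref{e:FI} converge.
Finally, for a general $f$, convolve it with a symmetric mollifier.
The gradients are uniformly bounded and converge almost everywhere, and $\nu$ has a density, so \eqref{e:FI} passes to the limit again.
\end{proof}

\section{Some applications of Theorem \ref{t:FI}}\label{s:App}

\subsection{Junta theorem}\label{s:Junta}

For a subspace $E$ and a function $h$ on $\R^n$, we set
$$
\Av_Eh(x) \coloneqq \int_{E^\perp} h(\pi_Ex+z)\, d\gamma_{E^\perp}(z).
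$$
For $K\in\K_s^n$, the function $p\coloneqq\Av_E\one_K$ is symmetric, and it is log-concave by Pr\'ekopa's theorem.
We also regard $p$ as a function on $E$, and we put
$$
\err(K,E) \coloneqq \|\one_K-p\|_{L^2(\gamma_n)}^2 = \int_E p(1-p)\, d\gamma_E = \frac12\|\one_K-p\|_{L^1(\gamma_n)}.
$$
This quantity does not increase when $E$ is enlarged.
We need two simple consequences of log-concavity.

\begin{lemma}\label{l:LC}
Let $K\in\K_s^n$.
\begin{itemize}
\item[(1)] If $\nu$ is a log-concave probability measure with a density and $q\coloneqq1-\nu(K)\le1/2$, then $\int_{\R^n\setminus K}\|x\|_K\,d\nu\le4q$.
\item[(2)] If $\err(K,E)\le\gamma_n(K)/4$, then $\err(K,E)\le45\int_Ep^2(1-p)\,d\gamma_E$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The dilation inequality of Lov\'asz--Simonovits and Gu\'edon \cite{LS93, Gu99} states that
\begin{equation}\label{e:LS}
1-\nu(tK)\le q^{(t+1)/2}, \qquad t\ge1.
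\end{equation}
Hence the integral is at most $q+\int_1^\infty q^{(t+1)/2}\,dt\le q(1+2/\log2)\le4q$.

(2) Set $m\coloneqq\gamma_n(K)$ and $G(t)\coloneqq\gamma_E(\{p\ge2^{-t}\})$.
We have $\int_{\{p<1/2\}}p\,d\gamma_E\le2\,\err(K,E)\le m/2$, and thus $G(1)\ge m/2$.
Define $r\ge0$ by $G(2)=(1+r)G(1)$. We claim that
$$
\int_{\{p<1/2\}}p\, d\gamma_E \le 2rG(1).
$$
If $r\ge1/2$, this follows from the two preceding bounds.
If $r<1/2$, we use that $G$ is log-concave, because $p$ and $\gamma_E$ are.
It gives $G(j+1)\le(1+r)G(j)$ for $j\ge1$, and so
$$
\int_{\{p<1/2\}}p\, d\gamma_E \le \sum_{j\ge1}2^{-j}\big(G(j+1)-G(j)\big) \le rG(1)\sum_{j\ge1}2^{-j}(1+r)^{j-1} = \frac{rG(1)}{1-r}.
$$
This proves the claim.
Now $rG(1)$ is the measure of $\{1/4\le p<1/2\}$, where $p^2(1-p)\ge3/64$.
On $\{p\ge1/2\}$, we have $p(1-p)\le2p^2(1-p)$.
Since $128/3+2\le45$, the assertion follows.
\end{proof}

\begin{proposition}\label{p:Junta}
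There is an absolute constant $C_0$ such that for any $K\in\K_s^n$ and $\ve>0$, some subspace $E$ satisfies $\dim E\le\exp(C_0I(K)/\ve)$ and $\err(K,E)\le\ve$.
\end{proposition}

\begin{proof}
Write $m\coloneqq\gamma_n(K)$ and $I\coloneqq I(K)$.
If $\ve\ge m(1-m)$, we take $E=\{0\}$.
Otherwise we replace $\ve$ by $\ve/8$, which only affects $C_0$.
In view of \eqref{e:Dil}, we may thus assume that $\ve\le m/8$ and $\ve\le I$. Set
$$
\eta\coloneqq\frac{\ve}{200I}, \qquad f(x)\coloneqq\frac{(\|x\|_K-1)_+}{\eta}, \qquad u\coloneqq e^{-f}.
$$
Since $t\mapsto\log\gamma_n(tK)$ is concave, \eqref{e:Russo} implies that
\begin{equation}\label{e:Growth}
\gamma_n((1+t)K)\le m\,e^{tI/m}, \qquad t\ge0.
\end{equation}
Using $\eta I/m\le1$, we get
\begin{equation}\label{e:Close}
\int(u-\one_K)^2\, d\gamma_n = \int_0^\infty2e^{-2t}\big(\gamma_n((1+\eta t)K)-m\big)\, dt \le \frac{\eta I}{2-\eta I/m} \le \frac{\ve}{200}.
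\end{equation}

\emph{Step 1: choice of $E$.}
Let
$$
\Sigma\coloneqq\frac1m\int_Kx\otimes x\, d\gamma_n=\Id-\frac1mA_K,
$$
and let $E_0$ be the span of the eigenvectors of $\Sigma$ with eigenvalues less than $1/2$.
Since $A_K\ge0$, we have $\dim E_0\le2I/m\le1/\eta$.
Write $\pi\coloneqq\pi_{E_0^\perp}$.
Any gradient $\xi$ of $\|\cdot\|_K$ satisfies $|\langle\xi,\cdot\rangle|\le1$ on $K$.
Hence $\langle\Sigma\xi,\xi\rangle\le1$, and therefore $|\pi\xi|^2\le2$.
By \eqref{e:Close}, the matrix
$$
B\coloneqq\int\pi\nabla u\otimes\pi\nabla u\, d\gamma_n
$$
satisfies $\tr B\le2\eta^{-2}\ve/200$.
Put $\lambda\coloneqq(\ve/200)e^{-10^5/\eta}$.
Let $E$ be the sum of $E_0$ and the span of the eigenvectors of $B$ with eigenvalues larger than $\lambda$. Then
$$
\dim E\le\eta^{-1}+2\eta^{-2}e^{10^5/\eta}\le e^{C/\eta},
$$
as required, and
\begin{equation}\label{e:Small}
\int(\partial_\theta u)^2\, d\gamma_n\le\lambda \qquad\text{for all unit vectors }\theta\in E^\perp.
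\end{equation}

\emph{Step 2: no subspace $F\supset E$ satisfies $\ve\le\err(K,F)\le2\ve$.}
Suppose that $F$ does, and set $p\coloneqq\Av_F\one_K$.
We apply Theorem \ref{t:FI} to $f$, the decomposition $F\oplus F^\perp$ and the measure $d\mu\coloneqq m^{-1}p\,d\gamma_F$.
On each translate of $F^\perp$, we have
$$
p(1-p)\le2\Var_{\gamma_{F^\perp}}(u)+2\int(u-\one_K)^2\,d\gamma_{F^\perp}.
$$
Since $2\ve\le m/4$, Lemma \ref{l:LC} (2) and \eqref{e:Close} give
$$
mV\ge\frac12\int_Fp^2(1-p)\, d\gamma_F-\frac{\ve}{200}\ge\frac{\ve}{90}-\frac{\ve}{200}\ge\frac{\ve}{200}.
$$
Since $m\nu\le\gamma_n$, \eqref{e:Small} gives $m\Lambda\le\lambda$.
Finally, $1-\nu(K)=\err(K,F)/m\le2\ve/m\le1/4$, and so Lemma \ref{l:LC} (1) gives
$$
m\int\langle x,\nabla f\rangle\, d\nu=\frac m\eta\int_{\R^n\setminus K}\|x\|_K\, d\nu\le\frac{8\ve}{\eta}.
$$
Therefore \eqref{e:FI} implies that
$$
\frac{\ve}{200}\cdot\frac{10^5}{\eta}\le48\cdot\frac{8\ve}{\eta},
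$$
that is, $500\le384$. This is a contradiction.

\emph{Step 3: adding one direction changes the error little.}
Let $F\supset E$, let $\theta\in F^\perp$ be a unit vector, and set $F'\coloneqq F\oplus\R\theta$.
Since $\Av_F=\Av_{F'}\Av_{\theta^\perp}$, we have
$$
\err(K,F)-\err(K,F')=\|\Av_{F'}\one_K-\Av_F\one_K\|_{L^2(\gamma_n)}^2\le\|\one_K-\Av_{\theta^\perp}\one_K\|_{L^2(\gamma_n)}^2.
$$
By \eqref{e:Close}, \eqref{e:Small} and the one-dimensional Gaussian Poincar\'e inequality, the last term is at most $2\ve/200+2\lambda\le\ve$.

Suppose now that $\err(K,E)>\ve$.
We enlarge $E$ one dimension at a time until we reach $\R^n$, where the error is $0$.
By Step 3, the last subspace in this chain with error at least $\ve$ has error at most $2\ve$.
This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Junta}]
Take $E$ from Proposition \ref{p:Junta} with $\ve/2$ in place of $\ve$, and set $L\coloneqq\{y\in E\mid p(y)\ge1/2\}$.
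This set is symmetric and convex, and
$$
\gamma_n\big(K\triangle\pi_E^{-1}(L)\big)=\int_E\min\{p,1-p\}\, d\gamma_E\le2\,\err(K,E)\le\ve.
$$
\end{proof}

\subsection{Kahn--Kalai--Linial inequality}\label{s:KKL}

We compare Proposition \ref{p:Junta} with the following lower bound, which comes from the dilation inequality and a co-area argument.

\begin{lemma}\label{l:Lower}
For any $K\in\K_s^n$ and any subspace $E$,
$$
\err(K,E)\ge\gamma_n(K)(1-\gamma_n(K))-\delta(K)\dim E.
$$
\end{lemma}

\begin{proof}
Let $p\coloneqq\Av_E\one_K$ and $m_t\coloneqq\gamma_E(\{p>t\})$.
The sets $\{p>t\}$ are symmetric and convex, so \eqref{e:Dil} in $E$ yields
\begin{align*}
\tr(\pi_EA_K)&=\int_E(\dim E-|y|^2)\,p(y)\, d\gamma_E(y)\ge\int_0^1m_t(1-m_t)\, dt\\
&=\frac12\iint|p(y)-p(y')|\, d\gamma_E(y)\, d\gamma_E(y')\ge\Var_{\gamma_E}(p),
\end{align*}
where we used $0\le p\le1$.
It remains to note that $\tr(\pi_EA_K)\le\delta(K)\dim E$ and $\Var_{\gamma_n}(\one_K)=\err(K,E)+\Var_{\gamma_E}(p)$.
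\end{proof}

For \eqref{e:KKL2}, we also use a theorem of Ball--Nguyen \cite{BN12}.
Let $Y$ be an isotropic log-concave random vector with spectral gap at least $\kappa$, let $Y'$ be an independent copy of $Y$, and let $G$ be a standard Gaussian vector.
Then the Shannon entropy $\mathrm{h}$ satisfies
\begin{equation}\label{e:BN}
\mathrm{h}\left(\frac{Y+Y'}{\sqrt2}\right)-\mathrm{h}(Y)\ge\frac{\kappa}{4(1+\kappa)}\big(\mathrm{h}(G)-\mathrm{h}(Y)\big).
\end{equation}

\begin{proof}[Proof of Corollary \ref{c:KKL}]
Let $m$, $I$ and $\Sigma$ be as in the proof of Proposition \ref{p:Junta}.
That proposition with $\ve=v/2$ and Lemma \ref{l:Lower} give $v/2\le\delta(K)\exp(2C_0I/v)$.
Since $I\ge v$ by \eqref{e:Dil}, we obtain $\log(v/\delta(K))\le(2C_0+1)I/v$, which is \eqref{e:KKL1}.

Assume next that $\delta(K)\le m/2$, so that $\frac12\Id\le\Sigma\le\Id$.
Let $X$ and $X'$ be independent with law $m^{-1}\one_K\,d\gamma_n$, and set $Z\coloneqq(X+X')/\sqrt2$.
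By \cite{BL76}, $X$ has spectral gap at least $1$.
Hence \eqref{e:BN} applies to $Y=\Sigma^{-1/2}X$ with $\kappa=1/2$.
The vectors $X$, $Z$ and $\Sigma^{1/2}G$ have the same second moment.
Thus, in terms of the relative entropy $\mathcal{H}$ with respect to $\gamma_n$, \eqref{e:BN} becomes
$$
\mathcal{H}(X)-\mathcal{H}(Z)\ge\frac1{12}\big(\mathcal{H}(X)-\mathcal{H}(\Sigma^{1/2}G)\big).
$$
Here $\mathcal{H}(X)=-\log m$.
Since $Z\in\sqrt2K$, Jensen's inequality and \eqref{e:Growth} give
$$
\mathcal{H}(Z)\ge-\log\gamma_n(\sqrt2K)\ge-\log m-\frac{I}{2m}.
$$
Since $-\log s\le2(1-s)$ on $[1/2,1]$, we also have
$$
\mathcal{H}(\Sigma^{1/2}G)=\frac12\tr(\Sigma-\Id-\log\Sigma)\le\frac12\tr(\Id-\Sigma)=\frac{I}{2m}.
$$
Therefore $-m\log m\le7I$. Together with \eqref{e:Dil}, this gives
$$
-v\log v\le-m\log m-(1-m)\log(1-m)\le8I.
$$
Combining this with \eqref{e:KKL1}, we obtain \eqref{e:KKL2}.
\end{proof}

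\subsection{Deviation inequality and Dvoretzky's theorem in the $\ell$-position}\label{s:Dvo}

Here we use Theorem \ref{t:FI} with $E=\{0\}$.

\begin{proof}[Proof of Corollary \ref{c:Dvo}]
A bound $Cn^{-c\ve}$ for a probability implies the bound $2n^{-c'\ve}$ with a smaller constant $c'$.
Hence it suffices to prove bounds of the first form, and we may suppose that $n$ exceeds an absolute constant.

(1) Write $\|\cdot\|\coloneqq\|\cdot\|_K$, normalize so that $\mathrm{med}=1$, and set $q(t)\coloneqq1-\gamma_n(tK)$.
Let $\theta$ be a unit vector.
Differentiating the condition of the $\ell$-position along $T=\exp(s(\theta\otimes\theta-\Id/n))$ at $s=0$, we get
$$
\int\|x\|\,\partial_\theta\|x\|\,\langle x,\theta\rangle\, d\gamma_n=\frac1n\int\|x\|^2\, d\gamma_n\le\frac Cn,
$$
where the last bound follows from \eqref{e:LS}.
For a nonnegative smooth convex function $h$ with bounded first and second derivatives, integration by parts gives
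$$
\int h\,\partial_\theta h\,\langle x,\theta\rangle\, d\gamma_n=\int\big((\partial_\theta h)^2+h\,\partial_\theta^2h\big)\, d\gamma_n\ge\int(\partial_\theta h)^2\, d\gamma_n.
$$
By mollification, we conclude that $\int(\partial_\theta\|x\|)^2\,d\gamma_n\le C/n$.

Set $\eta\coloneqq20000/\log n\le1$. We claim that
\begin{equation}\label{e:Halve}
q(t+\eta)\le\max\{q(t)/2,\,n^{-1/2}\}, \qquad t\in[1,2].
\end{equation}
Apply Theorem \ref{t:FI} to $f\coloneqq(\|\cdot\|-t)_+/\eta$.
The function $u=e^{-f}$ equals $1$ on a set of measure at least $1/2$, and it is at most $1/e$ on a set of measure $q(t+\eta)$.
Together with Lemma \ref{l:LC} (1) for $tK$, this gives
$$
V\ge\frac{(1-1/e)^2}{2}\,q(t+\eta)\ge\frac{q(t+\eta)}{6},
\qquad
\Lambda\le\frac{C}{n\eta^2},
\qquad
\int\langle x,\nabla f\rangle\, d\gamma_n\le\frac{8q(t)}{\eta}.
$$
If \eqref{e:Halve} fails, then $V\ge q(t)/12$, and $V/\Lambda\ge n^{1/4}$ because $n$ is large.
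Then \eqref{e:FI} gives $(\log n)/48\le384/\eta$, contrary to the choice of $\eta$.
This proves \eqref{e:Halve}.

Iterating \eqref{e:Halve} from $q(1)=1/2$, we obtain $q(1+\ve)\le\max\{2^{-\ve/\eta},n^{-1/2}\}$.
We also obtain $\gamma_n((1+\eta)K)\ge3/4$, and hence the concavity of $t\mapsto\log\gamma_n(tK)$ gives $\gamma_n((1-\ve)K)\le\frac12(2/3)^{\ve/\eta}$.
These two bounds prove (1).

(2) Let $\Gamma$ be an $n\times k$ matrix with independent standard Gaussian entries. Its range is Haar distributed.
Take an $\ve/20$-net of the unit sphere of $\R^k$ with at most $(60/\ve)^k\le\ve^{-7k}$ points.
By (1), outside an event of probability $2\ve^{-7k}n^{-c\ve/20}$, we have $|\|\Gamma\theta\|-1|\le\ve/20$ on the net.
The triangle inequality then gives $|\|\Gamma\theta\|-1|\le\ve/8$ on the whole sphere.
The same argument applies to the Euclidean norm divided by its median, since the Euclidean ball is in the $\ell$-position.
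Outside the two exceptional events, $\|x\|/|x|$ varies on the range of $\Gamma$ by a factor of at most
$$
\left(\frac{1+\ve/8}{1-\ve/8}\right)^2\le1+\ve.
$$
If $k\le c'\ve\log n/\log(1/\ve)$ with $c'\coloneqq c/280$, the exceptional probability is at most $4n^{-c\ve/40}$.
\end{proof}

\section{Return from sets to functions}\label{s:Re}

\subsection{Quasi-convex functions and norms}

A function is quasi-convex if all its sublevel sets are convex.
The next theorem is related to Theorem \ref{t:Junta} as \eqref{e:Tsuji} is related to the dilation inequality.

\begin{theorem}\label{t:QC}
For any symmetric quasi-convex Lipschitz function $f\colon\R^n\to[0,\infty)$ and $\ve\in(0,1)$, there is a subspace $E$ with $\dim E\le e^{C/\ve}$ such that
$$
\int_{\R^n}|f-\Av_Ef|\, d\gamma_n\le\ve\int_{\R^n}\langle x,\nabla f(x)\rangle\, d\gamma_n(x)+e^{-1/\ve}\int_{\R^n}f\, d\gamma_n.
$$
\end{theorem}

\begin{proof}
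For $t>0$, set $K_t\coloneqq\{f<t\}$, $q(t)\coloneqq1-\gamma_n(K_t)$ and $I_t\coloneqq I(K_t)$, where $I(\emptyset)\coloneqq0$.
Since $f=\int_0^\infty(1-\one_{K_t})\,dt$, we have $\int_0^\infty q(t)\,dt=\int f\,d\gamma_n$ and the co-area formula
$$
\int_0^\infty I_t\, dt=\int(|x|^2-n)f\, d\gamma_n=\int\langle x,\nabla f\rangle\, d\gamma_n.
$$
Put $\beta\coloneqq e^{-2/\ve}/3$. It suffices to find a subspace $E$ of the stated dimension such that
\begin{equation}\label{e:Level}
\|\one_{K_t}-\Av_E\one_{K_t}\|_{L^1(\gamma_n)}\le\ve I_t+3\beta q(t), \qquad t>0.
\end{equation}
This is trivial if $K_t$ is empty.
If $q(t)\le\beta$, it holds for every $E$, since the left hand side is at most $2q(t)$, and $2q(t)\le\ve I_t$ by \eqref{e:Dil}.

We divide the remaining values of $t$ into at most $\beta^{-2}+1$ classes according to the integer part of $q(t)/\beta^2$.
In each nonempty class, choose $s$ such that $I_s\le I_t+\beta^2$ for all $t$ in the class.
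Since $I_s>0$ by \eqref{e:Dil}, Proposition \ref{p:Junta} gives a subspace $E_s$ with $\dim E_s\le e^{2C_0/\ve}$ and $\err(K_s,E_s)\le\ve I_s/2$.
Let $E$ be the sum of these subspaces, so that $\dim E\le e^{C/\ve}$.
If $t$ is in the class of $s$, then $\gamma_n(K_t\triangle K_s)\le\beta^2$, because the sets are nested.
Hence the left hand side of \eqref{e:Level} is at most
$$
2\beta^2+\ve I_s\le\ve I_t+3\beta^2\le\ve I_t+3\beta q(t).
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Norm}]
Normalize so that $\int\|x\|\,d\gamma_n=1$.
For $f=\|\cdot\|$, we have $\langle x,\nabla f\rangle=f$, and so Theorem \ref{t:QC} gives a subspace $E$ with $\int|f-\Av_Ef|\,d\gamma_n\le2\ve$.
It remains to make $\Av_Ef$ homogeneous.

Set $k\coloneqq\lceil\ve^{-2}\rceil$.
If $\dim E^\perp\le k$, then $n\le e^{C/\ve}$ and we keep the original norm.
Otherwise, choose a $k$-dimensional subspace $F\subset E^\perp$, and define
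$$
r(x)\coloneqq\frac{|\pi_Fx|}{\sqrt k},
\qquad
\|x\|'\coloneqq\int_{E^\perp}\|\pi_Ex+r(x)z\|\, d\gamma_{E^\perp}(z).
$$
The function $(y,r)\mapsto\int\|y+rz\|\,d\gamma_{E^\perp}(z)$ is a seminorm on $E\times\R$.
It is even in $r$, and hence nondecreasing in $r\ge0$.
Thus $\|\cdot\|'$ is a seminorm which depends only on $\pi_{E\oplus F}x$.
By Jensen's inequality, $\int\|z\|\,d\gamma_{E^\perp}\le1$, and therefore
$$
\int\big|\|x\|'-\Av_Ef(x)\big|\, d\gamma_n\le\int|r-1|\, d\gamma_n\le\int|r^2-1|\, d\gamma_n\le\sqrt{2/k}\le2\ve.
$$
Replacing $\ve$ by $\ve/4$ finishes the proof.
\end{proof}

\subsection{Optimality}\label{s:Opt}

We finally check that the exponents in Theorem \ref{t:Junta} and Corollary \ref{c:Norm} cannot be improved, apart from the constant.

\begin{proposition}\label{p:Cube}
Let $0<\ve\le1/16$ and $n\ge1/\ve$, and let $K=(-r,r)^n$ satisfy $\gamma_n(K)=1-8\ve$.
Then $I(K)\le80\,\ve\log n$, and
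$$
\gamma_n\big(K\triangle\pi_E^{-1}(L)\big)\ge2\ve
$$
for any subspace $E$ with $\dim E\le n/(40\log n)$ and any Borel set $L\subset E$.
\end{proposition}

\begin{proof}
Set $w\coloneqq1-\gamma_1((-r,r))$.
From $(1-w)^n=1-8\ve$, we get $8\ve\le nw\le16\ve$.
We use the standard tail bounds
$$
\sqrt{\frac2\pi}\,\frac{r}{1+r^2}\,e^{-r^2/2}\le w\le e^{-r^2/2}.
$$
The second one and $w\ge n^{-2}$ give $r^2\le4\log n$. The first one and \eqref{e:Russo} then give
$$
I(K)=n(1-w)^{n-1}\sqrt{\frac2\pi}\,re^{-r^2/2}\le nw(1+r^2)\le80\,\ve\log n.
$$
By the symmetries of the cube, $\delta(K)=I(K)/n$.
Hence Lemma \ref{l:Lower} yields
$$
\gamma_n\big(K\triangle\pi_E^{-1}(L)\big)\ge\int_E\min\{p,1-p\}\, d\gamma_E\ge\err(K,E)\ge4\ve-2\ve.
$$
\end{proof}

For large $n$, we have $n/(40\log n)\ge\sqrt n\ge\exp(I(K)/(160\ve))$.
Thus Theorem \ref{t:Junta} is optimal for every $\ve\le1/16$.

For Corollary \ref{c:Norm}, let $n\ge32$ and $K_t\coloneqq(-t,t)^n$, and define $t_0<t_1$ by $\gamma_n(K_{t_0})=1/2$ and $\gamma_n(K_{t_1})=3/4$.
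On $[t_0,t_1]$, Proposition \ref{p:Cube} gives $t\frac{d}{dt}\gamma_n(K_t)=I(K_t)\le5\log n$, and so $t_1-t_0\ge t_0/(20\log n)$.
If $h$ is a function of $\pi_Ex$ with $\dim E\le n/(40\log n)$, the same proposition yields
$$
\int\big|\|x\|_\infty-h(x)\big|\, d\gamma_n\ge\int_{t_0}^{t_1}\gamma_n\big(K_t\triangle\{h<t\}\big)\, dt\ge\frac{t_0}{320\log n}\ge\frac{c}{\log n}\int\|x\|_\infty\, d\gamma_n,
$$
where we used Lemma \ref{l:LC} (1) in the last step.
Hence $e^{c/\ve}$ directions can be necessary in Corollary \ref{c:Norm}.

\appendix

\section{Appendix}

We prove Lemma \ref{l:Moment}.
The existence of the moment map is due to Cordero-Erausquin--Klartag \cite{CK15}, and upper bounds for its derivative appear in \cite{Kl14, Fa19}.
We need a two-sided bound in order to have a complete metric, so we include a short construction.

We use Caffarelli's contraction theorem \cite{Ca00} in the following form (see also \cite{Ko11}).
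If $e^{-U_0}$ and $e^{-U_1}$ are smooth probability densities on $\R^k$ with $\nabla^2U_0\le\alpha_0\Id$ and $\nabla^2U_1\ge\alpha_1\Id$, where $\alpha_0,\alpha_1>0$, then the Brenier map from the first to the second is $\sqrt{\alpha_0/\alpha_1}$-Lipschitz.

\begin{proof}[Proof of Lemma \ref{l:Moment}]
Let $\mathcal{C}$ be the set of symmetric functions $\varphi$ on $\R^k$ with $\varphi(0)=0$ such that $\varphi-|\cdot|^2/(2b)$ and $|\cdot|^2/(2a)-\varphi$ are convex.
This set is convex and compact for locally uniform convergence.
For $\varphi\in\mathcal{C}$, let $\mu_\varphi$ be the probability measure with density proportional to $e^{-\varphi}$.
Let $\mathcal{T}\varphi$ be the convex function vanishing at $0$ whose gradient pushes $\mu_\varphi$ forward to $\mu$.
It is unique \cite{Mc95}, and hence symmetric.

If $\varphi$ is smooth, then Caffarelli's theorem shows that $\nabla\mathcal{T}\varphi$ is $a^{-1}$-Lipschitz and that its inverse is $b$-Lipschitz.
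Thus $\mathcal{T}\varphi\in\mathcal{C}$.
Next, suppose that $\varphi_j\to\varphi$ in $\mathcal{C}$ and $\mathcal{T}\varphi_j\in\mathcal{C}$.
The densities of $\mu_{\varphi_j}$ converge in $L^1$, and convergence in $\mathcal{C}$ implies locally uniform convergence of gradients.
Hence the gradient of any limit point of $\mathcal{T}\varphi_j$ pushes $\mu_\varphi$ forward to $\mu$, and by uniqueness $\mathcal{T}\varphi_j\to\mathcal{T}\varphi$.
Since smooth functions are dense in $\mathcal{C}$, it follows that $\mathcal{T}$ maps $\mathcal{C}$ into itself and is continuous.

By the Schauder--Tychonoff theorem, $\mathcal{T}$ has a fixed point.
After adding a constant, we obtain a function $\varphi$ such that $e^{-\varphi}$ is a probability density and the bi-Lipschitz map $\nabla\varphi$ pushes it forward to $\mu$.
Thus $\varphi$ is a strictly convex Alexandrov solution of
$$
\det\nabla^2\varphi=e^{W(\nabla\varphi)-\varphi},
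$$
whose right hand side is positive and locally Lipschitz.
By Caffarelli's interior regularity theorem \cite{Ca90} and Schauder estimates, $\varphi$ is smooth.

Define $\tau\coloneqq\nabla^2\varphi\circ(\nabla\varphi)^{-1}$, so that $b^{-1}\Id\le\tau\le a^{-1}\Id$.
The map $\nabla\varphi$ is a measure preserving isometry from $(\R^k,\nabla^2\varphi,e^{-\varphi}d\xi)$ onto $(\R^k,\tau^{-1},\mu)$.
Kolesnikov \cite[Section 4]{Ko14} showed that if a smooth Brenier map $\nabla\varphi$ pushes $e^{-U_0}$ forward to $e^{-W}$, then the Bakry--\'Emery tensor of $(\R^k,\nabla^2\varphi,e^{-U_0}d\xi)$ is bounded from below by
$$
\frac12\nabla^2U_0+\frac12\nabla^2\varphi\;\nabla^2W(\nabla\varphi)\;\nabla^2\varphi.
$$
In our case $U_0=\varphi$ and $W$ is convex, so \eqref{e:CD} follows.
Finally, integrating by parts as in \cite{Fa19}, we get
\begin{align*}
\int\tr(\tau\nabla^2\Theta)\, d\mu&=\int\mathrm{div}\big(\nabla\Theta\circ\nabla\varphi\big)\,e^{-\varphi}\, d\xi\\
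&=\int\langle\nabla\Theta\circ\nabla\varphi,\nabla\varphi\rangle\,e^{-\varphi}\, d\xi=\int\langle y,\nabla\Theta(y)\rangle\, d\mu(y),
\end{align*}
which is \eqref{e:Stein}.
\end{proof}

\end{document}
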